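\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\medskip}
\newcommand{\bremark}{\noindent{\bf Remark: }}
\newcommand{\fact}[2]{\medskip\noindent{\bf (#1)} {\em #2}\medskip}
\newcommand{\gt}{\operatorname{gt}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\title{Translation invariant ${\cal L}_1$-subspaces of $L^1(G)$\\
and a problem of Bourgain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact abelian group and let $\Lambda$ be any set of characters outside the coset ring. Then some bounded operator from $L^1_\Lambda(G)$ into a Hilbert space is not 2-absolutely summing. Hence every translation invariant subspace of $L^1(G)$ which is an ${\cal L}_1$-space is complemented, which answers a question of Bourgain. The norm of the projection is controlled uniformly in $G$, and the characterization extends to closed ideals on all locally compact abelian groups. Commutativity is essential: for a certain solvable compact group $G$, the space $L^1(G)$ has an uncomplemented left invariant subspace isomorphic to $L^1$.
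\end{abstract}

\noindent{\bf Mathematics Subject Classification:} 46B03, 43A46, 43A20.

\medskip
\noindent{\bf Keywords:} ${\cal L}_1$-space, GT-space, coset ring, quasi-Cohen set, Riesz product.

\setcounter{section}{-1}
\section{Introduction}

Having shown in 1981 that an isomorphic copy of an $L^1$-space need not be complemented in $L^1$, Bourgain \cite{B} asked whether this can happen to a translation invariant subspace. Let $G$ be a compact abelian group with dual $\Gamma$, and for $\Lambda\subset\Gamma$ let $L^1_\Lambda(G)$ be the closed span of $\Lambda$ in $L^1(G)$. By theorems of Cohen \cite{C} and Rudin \cite{R2}, this space is complemented exactly when $\Lambda$ belongs to the {\em coset ring}, the Boolean algebra generated by the cosets of subgroups of $\Gamma$. The question is therefore whether $L^1_\Lambda(G)$ can be isomorphic to $L^1$ for any other $\Lambda$.

Kalton and Pe\l czy\'nski \cite{KP} excluded the natural candidates, the complements of infinite Sidon sets. For such $\Lambda$ they proved that $L^1_\Lambda(G)$ is uncomplemented in its second dual and admits an operator into a Hilbert space which is not 2-summing. Johnson \cite{J} added that it fails Gordon--Lewis local unconditional structure. Earlier, Kwapie\'n and Pe\l czy\'nski \cite{KwP} had shown that if all operators from $L^1_\Lambda(G)$ into a Hilbert space are 2-summing, then $\Lambda$ is a {\em quasi-Cohen set}. This means that the Fourier transform of some measure vanishes off $\Lambda$ and has modulus at least 1 on $\Lambda$ (see also \cite{LL}). The complements of Sidon sets pass this test by Drury's lemma \cite{Dr}.

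We answer Bourgain's question in the negative for every compact abelian group. We show (Corollary \ref{cor-4.1}) that {\em every operator from $L^1_\Lambda(G)$ into a Hilbert space is 2-summing if and only if $\Lambda$ belongs to the coset ring}. This is a special case of a theorem on closed ideals in the group algebras of locally compact abelian groups (Theorem \ref{thm-3.1}). The result is uniform in the group, so it has content for finite groups too. We also show that the other two conclusions, those on the second dual and on unconditional structure, hold for {\em every} quasi-Cohen set outside the coset ring (Theorem \ref{thm-4.1}).

The main step is an idempotent theorem for sets whose indicator is only a uniform limit of Fourier--Stieltjes transforms (Theorem \ref{thm-2.1}). If such a set is not in the coset ring, then either it or its complement contains a sequence on which Riesz products interpolate exactly. The first alternative is impossible for a quasi-Cohen set. The second puts $c_0$ in the quotient $L^1(G)/L^1_\Lambda(G)$, where the Banach space theorems of \cite{KP} and \cite{J} apply.

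For the groups $\Z_2^n$, an idempotent theorem of this kind, with explicit bounds, is due to Cheung, Hatami, Zhao and Zilberstein \cite{CHZZ}, who leave other groups as a problem. Their hypothesis, like ours, is a variant of the arithmetic connectivity of Green and Sanders \cite{GS}. For the Cantor group their theorem could replace ours. Their proof uses additive combinatorics. We work instead in a weak closure of $\Gamma$ and use its minimal idempotents, a method which comes from Amemiya and It\^o \cite{AI} and from Host, M\'ela and Parreau \cite{HP,HMP}.

In the last section we show that Bourgain's question has an affirmative answer if the compact group is allowed to be non-abelian and invariance means left invariance (Theorem \ref{thm-5.1}). We do not know what happens for two-sided ideals on such groups. Also, our uniform bounds come from a compactness argument and are not explicit.

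\section{Auxiliary lemmas}

Scalars are complex. For a Banach space $X$ let $\gt(X)\in[0,\infty]$ be the least $K$ such that $\pi_2(u)\le K\|u\|$ for all $u:X\to\ell^2$. By the closed graph theorem, $\gt(X)$ is finite if all these operators are 2-summing. If they are all 1-summing, $X$ is called a {\em GT-space}. Grothendieck's theorem says that ${\cal L}_1$-spaces are GT-spaces (see \cite{DJT}). We use the following results, in which $X$ is a closed subspace of $L^1(\mu)$.

\fact{KP}{{\rm \cite[Proposition 2.2, Theorem 3.1, Corollary 4.4]{KP}} If $L^1(\mu)/X$ contains the spaces $\ell^\infty_n$ uniformly, then $\gt(X)=\infty$. If $\mu$ is finite and $L^1(\mu)/X$ contains $c_0$, then $X$ is uncomplemented in $X^{**}$.}

\fact{J}{{\rm \cite{J}} If $L^1(\mu)/X$ contains the spaces $\ell^\infty_n$ uniformly, then $X$ fails Gordon--Lewis local unconditional structure.}

\begin{lemma}\label{lem-1.1}
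For every $K$ there is an integer $n(K)$ such that, whenever $X\subset L^1(\mu)$ and $\gt(X)\le K$, no subspace of $L^1(\mu)/X$ is 2-isomorphic to $\ell^\infty_{n(K)}$.
\end{lemma}

\bproof Otherwise take a counterexample $X_n\subset L^1(\mu_n)$ for each $n$, and form the $\ell^1$-sums $X\subset F$. Then $F$ is an $L^1$-space and $F/X$ contains the $\ell^\infty_n$ uniformly. Let $u:X\to\ell^2$ be bounded. Its restriction to $X_n$ has 2-summing norm at most $K\|u\|$, so it extends to $L^1(\mu_n)$ with norm at most $K\|u\|$. Thus $u$ extends to $F$ and is 2-summing. This contradicts (KP). \eproof

Dual groups are written multiplicatively. For a discrete abelian group $\Gamma$, we denote by $B(\Gamma)$ the algebra of Fourier transforms of measures on the compact dual of $\Gamma$, with the measure norm. Given a sequence $(\gamma_i)$ in $\Gamma$ and a finitely supported sequence $\varepsilon$ with values in $\{-1,0,1\}$, put
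\[
\gamma^\varepsilon=\prod\gamma_i^{\varepsilon_i},\qquad
|\varepsilon|=\sum|\varepsilon_i|,\qquad s(\varepsilon)=\sum\varepsilon_i .
\]
We call $\gamma^\varepsilon$ a {\em long word} if $s(\varepsilon)=1$ and $|\varepsilon|\ge3$.

\medskip
\noindent{\bf Definition.} A finite or infinite sequence of elements of $A\subset\Gamma$ is {\em isolated in $A$} if none of its long words belongs to $A$.

\medskip
If $(\gamma_1,\dots,\gamma_{n+1})$ is isolated in $A$, then
\begin{equation}\label{eq-1.1}
\gamma^\varepsilon\ne1\quad\mbox{for all nonzero $\varepsilon\in\{-1,0,1\}^n$ with $s(\varepsilon)=0$.}
\end{equation}
Indeed, otherwise $\gamma^\varepsilon\gamma_{n+1}$ would be a long word lying in $A$. In particular $\gamma_1,\dots,\gamma_n$ are distinct. The next lemma is a standard use of Riesz products.

\begin{lemma}\label{lem-1.2}
Let $\gamma_1,\dots,\gamma_n$ be characters of a locally compact abelian group $G$. Let $\sigma$ be a probability measure on $G$ with $\int\gamma^\varepsilon d\sigma=0$ for all nonzero $\varepsilon$ with $s(\varepsilon)=0$. If $|z_i|\le1$ for $i\le n$, then there is a function $P_z$ such that $\int|P_z|\,d\sigma\le2$ and $P_z-\sum z_i\gamma_i$ is a linear combination of long words.
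\end{lemma}

\bproof Put
\[
P_z=\frac1\pi\int_0^{2\pi}e^{-it}\prod_{i=1}^n\bigl(1+\Re(e^{it}z_i\gamma_i)\bigr)\,dt .
\]
When the product is expanded, only the terms with $s(\varepsilon)=1$ survive the integration. Those with $|\varepsilon|=1$ give $\sum z_i\gamma_i$. The product is nonnegative, and by the assumption on $\sigma$ its integral with respect to $dt\,d\sigma$ is $2\pi$. \eproof

\begin{lemma}\label{lem-1.3}
Suppose that $b\in B(\Gamma)$ vanishes off $A$ and $|b|\ge1$ on $A$. Then a sequence isolated in $A$ has at most $12\|b\|^2+1$ terms.
\end{lemma}

\bproof Let $b=\hat\nu$ and let $(\gamma_1,\dots,\gamma_{n+1})$ be isolated in $A$. By (\ref{eq-1.1}), Lemma \ref{lem-1.2} applies to the Haar measure of the dual of $\Gamma$. Since $\nu*P_z=\sum_{i\le n} z_ib(\gamma_i)\gamma_i$, this sum has $L^1$-norm at most $2\|b\|$. Averaging over $z_i=\pm1$ and using Khinchin's inequality, we get $\sqrt{n/3}\le2\|b\|$. \eproof

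In the remaining two lemmas $G$ is a locally compact abelian group, $\Gamma$ is its dual, and $\Gamma_d$ is $\Gamma$ with the discrete topology. Let $I$ be a closed ideal of $L^1(G)$, that is, a closed translation invariant subspace. Its {\em hull} is the closed set
\[
E=\{\gamma\in\Gamma:\hat f(\gamma)=0\mbox{ for all }f\in I\}.
\]
Recall that $I$ contains every $f$ for which $\hat f$ has compact support disjoint from $E$ \cite[Chapter 7]{R1}. There are also functions $k\ge0$ with $\int k=1$ for which $\hat k$ has compact support in a prescribed neighbourhood of 1. Consequently, given finite sets $F\subset\Gamma\setminus E$ and $F'\subset\Gamma\setminus\{1\}$, we can choose $k$ so that
\begin{equation}\label{eq-1.2}
k\ge0,\qquad \int k=1,\qquad \gamma k\in I\ \ (\gamma\in F),\qquad \int\gamma k=0\ \ (\gamma\in F').
\end{equation}
If $G$ is compact, $k=1$ will do.

\begin{lemma}\label{lem-1.4}
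If $(\gamma_1,\dots,\gamma_{n+1})$ is isolated in $E$, then $L^1(G)/I$ has a subspace 2-isomorphic to $\ell^\infty_n$. If $G$ is compact and some infinite sequence is isolated in $E$, then $L^1(G)/I$ contains $c_0$.
\end{lemma}

\bproof Choose $k$ as in (\ref{eq-1.2}), where $F$ consists of the long words and $F'$ of the characters in (\ref{eq-1.1}). Apply Lemma \ref{lem-1.2} with $d\sigma=k\,dx$. Since $P_zk-\sum_{i\le n}z_i\gamma_ik\in I$, homogeneity gives the right-hand inequality in
\[
\max|z_i|\le\dist\Bigl(\sum_{i\le n}z_i\gamma_ik,\ I\Bigr)\le2\max|z_i| .
\]
For the left-hand one, note that the functional $f\mapsto\hat f(\gamma_j)$ has norm one, vanishes on $I$, and takes the value $z_j$ at the sum. In the compact case we use $k=1$ for all $n$. \eproof

For compact groups the last lemma is essentially contained in \cite{KwP}.

\begin{lemma}\label{lem-1.5}
If $\gt(I)\le K$, then there is a real $b\in B(\Gamma_d)$ with $\|b\|\le K^2$, $b=0$ on $E$ and $b\ge1$ off $E$.
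\end{lemma}

\bproof Let $F\subset\Gamma\setminus E$ be finite and nonempty, and let $M>K^2$. We claim that some $g\in I$ with $\|g\|_1\le M$ satisfies $\Re\hat g\ge1$ on $F$. If not, separation in $\mathbb R^F$ gives numbers $a_\gamma\ge0$ with $\sum_Fa_\gamma=M$ and
\[
\sum_{\gamma\in F}a_\gamma\Re\hat g(\gamma)\le\|g\|_1\qquad(g\in I).
\]
For $f\in I$ there is $g\in I$ with $\hat g=|\hat f|^2$ and $\|g\|_1\le\|f\|_1^2$. Hence $uf=(\sqrt{a_\gamma}\hat f(\gamma))_{\gamma\in F}$ defines a contraction $u:I\to\ell^2(F)$.

Take $k$ as in (\ref{eq-1.2}), with $F'$ the set of quotients of distinct elements of $F$. The elements of $F$ are orthonormal in $L^2(k\,dx)$, so $\|\sum c_\gamma\gamma k\|_1\le(\sum|c_\gamma|^2)^{1/2}$. Therefore
\[
M=\sum_{\gamma\in F}\|u(\gamma k)\|^2\le\pi_2(u)^2\le K^2,
\]
a contradiction. This proves the claim. Closed balls of $B(\Gamma_d)$ are compact for pointwise convergence, so we may take for $b$ a cluster point of the functions $\Re\hat g$ as $F$ increases and $M$ decreases to $K^2$. \eproof

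\section{Sets whose indicator is close to a Fourier--Stieltjes transform}

In this section $\Gamma$ is a discrete abelian group and $\Lambda\subset\Gamma$. We assume that
\begin{equation}\label{eq-2.1}
\mbox{some real $b\in B(\Gamma)$ satisfies $b\le0$ off $\Lambda$ and $b\ge1$ on $\Lambda$.}
\end{equation}
By the Weierstrass theorem, this is equivalent to $1_\Lambda$ being a uniform limit of elements of $B(\Gamma)$. Let $\cal B$ be the Boolean algebra generated by the translates of $\Lambda$. Let $\cal R$ be the additive group of functions on $\Gamma$ generated by the indicators of cosets of those subgroups which belong to $\cal B$.

\begin{theorem}\label{thm-2.1}
Assume {\rm(\ref{eq-2.1})}. If no infinite sequence is isolated in $\Lambda$ or in $\Gamma\setminus\Lambda$, then $1_\Lambda\in\cal R$. In particular $\Lambda$ belongs to the coset ring.
\end{theorem}

Conversely, by Lemma \ref{lem-1.3}, no infinite sequence is isolated in a member of the coset ring.

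We prepare for the proof. Choose a measure $\mu$ on the dual of $\Gamma$ such that
\[
\Bigl|\int\gamma\,d\mu-1_\Lambda(\gamma)\Bigr|\le\frac15\qquad(\gamma\in\Gamma).
\]
Let $S$ be the weak closure of the image of $\Gamma$ in $L^2(|\mu|)$, with the weak topology, and let $\|\cdot\|_1$ denote the norm of $L^1(|\mu|)$. The set $S$ is compact and consists of functions of modulus at most 1. It is closed under conjugation and multiplication, and multiplication is separately continuous.

For $\chi\in S$, the number $\int\chi\,d\mu$ is within $1/5$ of 0 or of 1. Denote this integer by $\varphi(\chi)$. Then $\varphi:S\to\{0,1\}$ is continuous, it equals $1_\Lambda$ on $\Gamma$, and
\begin{equation}\label{eq-2.2}
\|\chi-\chi'\|_1<\tfrac12\quad\Longrightarrow\quad
\varphi(\chi\theta)=\varphi(\chi'\theta)\ \mbox{ for all }\theta\in S .
\end{equation}
Let $e(\chi)$ be the indicator of the set $\{|\chi|=1\}$. It is the norm limit of $|\chi|^{2k}$, so it is an idempotent of $S$. Clearly $e(\chi\theta)=e(\chi)e(\theta)$.

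Theorem \ref{thm-2.1} follows at once from the next two lemmas.

\begin{lemma}\label{lem-2.1}
If $\varphi(\chi)\ne\varphi(\chi e(\chi))$ for some $\chi\in S$, then some infinite sequence is isolated in $\Lambda$ or in $\Gamma\setminus\Lambda$.
\end{lemma}

\bproof By continuity, $\varphi(\chi|\chi|^{2k})=\varphi(\chi e(\chi))$ for all large $k$. Let $k_0\ge0$ be the last index for which this fails, and put $\psi=\chi|\chi|^{2k_0}$. Then
\begin{equation}\label{eq-2.3}
\varphi(\psi|\psi|^{2q})\ne\varphi(\psi)\qquad(q\ge1).
\end{equation}
We choose $\gamma_1,\gamma_2,\ldots\in\Gamma$ so that the following holds for every $n$. If $\varepsilon\in\{-1,0,1\}^n$ has $p$ entries equal to 1 and $q$ entries equal to $-1$, and if $j,k\ge0$ satisfy $p+j-q-k=1$, then
\begin{equation}\label{eq-2.4}
\varphi(\gamma^\varepsilon\psi^j\bar\psi^k)=\varphi(\psi^{p+j}\bar\psi^{q+k}).
\end{equation}
For $n=0$ there is nothing to prove. Suppose that $\gamma_1,\dots,\gamma_n$ have been chosen, and let
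\[
\Theta=\{\gamma^\varepsilon\psi^j\bar\psi^k:\ \varepsilon\in\{-1,0,1\}^n,\ j,k\ge0,\ |j-k|\le n+2\}.
\]
Since the powers $|\psi|^{2l}$ converge in norm, $\Theta$ is a finite union of norm convergent sequences. By (\ref{eq-2.2}), only finitely many of the continuous functions $\eta\mapsto\varphi(\eta\theta)$, $\theta\in\Theta$, are distinct. As $\Gamma$ is dense in $S$, there is $\gamma_{n+1}\in\Gamma$ with
\[
\varphi(\gamma_{n+1}\theta)=\varphi(\psi\theta),\qquad
\varphi(\bar\gamma_{n+1}\theta)=\varphi(\bar\psi\theta)\qquad(\theta\in\Theta).
\]
These identities reduce (\ref{eq-2.4}) for $n+1$ to (\ref{eq-2.4}) for $n$.

Now take $j=k=0$. If $s(\varepsilon)=1$ and $|\varepsilon|=2q+1$, we obtain $1_\Lambda(\gamma^\varepsilon)=\varphi(\psi|\psi|^{2q})$. By (\ref{eq-2.3}), the sequence $(\gamma_i)$ is isolated in $\Lambda$ if $\varphi(\psi)=1$, and in $\Gamma\setminus\Lambda$ if $\varphi(\psi)=0$. \eproof

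\begin{lemma}\label{lem-2.2}
Suppose that
\begin{equation}\label{eq-2.5}
\varphi(\chi)=\varphi(\chi e(\chi))\qquad(\chi\in S).
\end{equation}
Then $1_\Lambda\in\cal R$.
\end{lemma}

\bproof For $\theta\in S$ define $\varphi_\theta$ on $\Gamma$ by $\varphi_\theta(\gamma)=\varphi(\gamma\theta)$. We first note that the level sets of $\varphi_\theta$ belong to $\cal B$. Indeed, by Mazur's theorem some convex combination $\sum c_j\theta_j$ of elements of $\Gamma$ satisfies $\|\theta-\sum c_j\theta_j\|_1<1/10$. Then
\[
\Bigl|\varphi_\theta(\gamma)-\sum c_j1_\Lambda(\gamma\theta_j)\Bigr|<\frac15+\frac1{10}+\frac15=\frac12,
\]
so $\varphi_\theta(\gamma)$ is determined by the numbers $1_\Lambda(\gamma\theta_j)$.

Call an idempotent $h\in S$ {\em bad} if $\varphi_h\notin\cal R$. Assume, for a contradiction, that 1 is bad. The infimum of a chain of idempotents is a norm limit of members of the chain. So, by (\ref{eq-2.2}), the infimum of a chain of bad idempotents is a bad idempotent of $S$. By Zorn's lemma there is a minimal bad idempotent $h$. Put
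\[
{\cal I}=\{g\in S:\ g^2=g,\ g\le h,\ g\ne h\}.
\]
For $g\in\cal I$ we have $\varphi_g\in\cal R$, and hence $\|h-g\|_1\ge1/2$ by (\ref{eq-2.2}). Therefore every $\eta$ in the closure of $\cal I$ satisfies $0\le\eta\le h$ and $\int(h-\eta)\,d|\mu|\ge1/2$. It follows that $e(\eta)\in\cal I$.

\medskip
\noindent{\em Claim. There are $e_1,\dots,e_m\in\cal I$ such that each $g\in\cal I$ satisfies, for some $i$,}
\begin{equation}\label{eq-2.6}
\varphi(g\theta)=\varphi(ge_i\theta)\qquad\mbox{for all }\theta\in S.
\end{equation}
(If $\cal I$ is empty, take $m=0$.) Let $\eta$ be in the closure of $\cal I$, and put $e=e(\eta)$. By compactness it suffices to show that (\ref{eq-2.6}) holds, with $e$ in place of $e_i$, for all $g\in\cal I$ in some neighbourhood of $\eta$. Otherwise there are nets $g_\alpha\to\eta$ and $\theta_\alpha$ with $\varphi(g_\alpha\theta_\alpha)\ne\varphi(g_\alpha\theta_\alpha e)$. We may assume that $g_\alpha\theta_\alpha$ converges to some $\chi\in S$. By continuity, $\varphi(\chi)\ne\varphi(\chi e)$. On the other hand, $|g_\alpha\theta_\alpha|\le g_\alpha$ gives $|\chi|\le\eta$, whence $e(\chi)\le e$. Applying (\ref{eq-2.5}) to $\chi e$ and to $\chi$, we get
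\[
\varphi(\chi e)=\varphi(\chi e(\chi))=\varphi(\chi).
\]
This contradiction proves the claim.

\medskip
For $T\subset\{1,\dots,m\}$ put $e_T=h\prod_{i\in T}e_i$, and define
\[
\Phi(\chi)=\sum_T(-1)^{|T|}\varphi(\chi e_T)\qquad(\chi\in S).
\]
This function is continuous and integer valued, and $\Phi(\chi h)=\Phi(\chi)$. We have $e_\emptyset=h$, while $e_T\in\cal I$ for $T\ne\emptyset$. So to contradict the badness of $h$ it is enough to prove that the restriction of $\Phi$ to $\Gamma$ lies in $\cal R$.

Suppose that $\chi\in S$ and that $g=e(\chi)h$ differs from $h$. Then $g\in\cal I$. With $i$ as in the claim, (\ref{eq-2.5}) and (\ref{eq-2.6}) give
\[
\varphi(\chi e_T)=\varphi(g\chi e_T)=\varphi(ge_i\chi e_T).
\]
The last expression is unchanged when $i$ is added to or removed from $T$. Hence $\Phi(\chi)=0$.

It follows that every element of the weakly compact set
\[
Z=\{\chi\in S:\ \chi=\chi h,\ \Phi(\chi)\ne0\}
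\]
has modulus $h$. Thus $Z$ lies on a sphere of $L^2(|\mu|)$ and is norm compact. It contains $\gamma h$ whenever $\gamma\in\Gamma$ and $\Phi(\gamma)\ne0$. Consider the subgroup
\[
H=\{\gamma\in\Gamma:\ \Phi(\gamma\theta)=\Phi(\theta)\mbox{ for all }\theta\in\Gamma\}.
\]
By (\ref{eq-2.2}), $\|\gamma h-\gamma'h\|_1<1/2$ implies $\gamma H=\gamma'H$. So the support of $\Phi$ in $\Gamma$ consists of finitely many cosets $\theta_1H,\dots,\theta_rH$, and $\Phi$ is constant on each of them.

If $r=0$ we are done. Otherwise it remains to check that $H\in\cal B$. If $\Phi(\gamma\theta_j)=\Phi(\theta_j)$ for all $j\le r$, then multiplication by $\gamma$ permutes these $r$ cosets and preserves $\Phi$, so $\gamma\in H$. Thus $H$ is defined by these $r$ conditions. Each of them defines a set in $\cal B$, by the first paragraph of the proof. \eproof

Because the subgroups obtained belong to $\cal B$, the theorem has a uniform version.

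\begin{corollary}\label{cor-2.1}
For all $M$ and $n$ there is an integer $L$ with the following property. Let $\Gamma$ be an abelian group and let $\Lambda\subset\Gamma$ satisfy {\rm(\ref{eq-2.1})} with $\|b\|\le M$. Suppose that no sequence of $n$ terms is isolated in $\Lambda$ or in $\Gamma\setminus\Lambda$. Then $1_\Lambda$ is a sum of at most $L$ functions $\pm1_C$, where each $C$ is a coset.
\end{corollary}

\bproof Otherwise, for each $m$ choose $\Gamma_m,\Lambda_m,b_m$ satisfying the hypotheses but for which $m$ functions do not suffice. Let $\Lambda\subset\Gamma$ be the ultraproduct of the pairs $\Lambda_m\subset\Gamma_m$ along a free ultrafilter. Each $b_m$ is a coefficient of a unitary representation of $\Gamma_m$, given by two vectors of norm at most $\sqrt M$. Hence $b((\gamma_m))=\lim b_m(\gamma_m)$ is a coefficient of the ultraproduct representation, and $b\in B(\Gamma)$ by Bochner's theorem. So (\ref{eq-2.1}) holds. By \L o\'s's theorem, no sequence of $n$ terms is isolated in $\Lambda$ or in its complement.

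Theorem \ref{thm-2.1} now gives $1_\Lambda=\sum_{j\le L}\pm1_{\theta_jH_j}$ with subgroups $H_j\in\cal B$. Being a Boolean combination of translates of $\Lambda$, each $H_j$ is an ultraproduct of sets $H_{j,m}\subset\Gamma_m$. By \L o\'s's theorem again, for almost all $m$ these sets are subgroups and $1_{\Lambda_m}$ has the corresponding representation with $L$ terms. For $m\ge L$ this is a contradiction. \eproof

\section{Closed ideals which are GT-spaces}

Let $G$ be a locally compact abelian group with dual $\Gamma$. For the easier direction of our main result we need the following theorem of Gilbert \cite{Gi}, Schreiber \cite{S}, and Liu, van Rooij and Wang \cite{LRW}.

\fact{GS}{If a closed set $E\subset\Gamma$ belongs to the coset ring of $\Gamma_d$, then exactly one closed ideal of $L^1(G)$ has hull $E$, and this ideal has a bounded approximate identity.}

\begin{theorem}\label{thm-3.1}
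For a closed ideal $I$ of $L^1(G)$ with hull $E$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] every bounded operator from $I$ into $\ell^2$ is 2-summing;
\item[(ii)] $I$ is a GT-space;
\item[(iii)] $I$ is an ${\cal L}_1$-space;
\item[(iv)] $I^\perp$ is complemented in $L^\infty(G)$;
\item[(v)] $I$ has a bounded approximate identity;
\item[(vi)] $E$ belongs to the coset ring of $\Gamma_d$.
\end{itemize}
Moreover, for each $K$ there is a number $L(K)$, independent of $G$ and $I$, such that if $\gt(I)\le K$, then $1_{\Gamma\setminus E}$ is a sum of at most $L(K)$ functions $\pm1_C$ with $C$ a coset in $\Gamma_d$.
\end{theorem}

\bproof Suppose that $\gt(I)\le K$, and put $\Lambda=\Gamma\setminus E$. Lemma \ref{lem-1.5} gives $b\in B(\Gamma_d)$ with $\|b\|\le K^2$, $b=0$ on $E$ and $b\ge1$ on $\Lambda$. By Lemma \ref{lem-1.3}, a sequence isolated in $\Lambda$ has at most $12K^4+1$ terms. By Lemmas \ref{lem-1.4} and \ref{lem-1.1}, a sequence isolated in $E$ has at most $n(K)$ terms. Corollary \ref{cor-2.1} now yields the last assertion, and with it (i) $\Rightarrow$ (vi).

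The other implications are known. (vi) $\Rightarrow$ (v) is (GS).

(v) $\Rightarrow$ (iv). Let $(v_\alpha)$ be a bounded approximate identity of $I$, and define $T_\alpha:L^1(G)\to I$ by $T_\alpha f=v_\alpha*f$. A cluster point of the adjoints $T_\alpha^*$ in the weak$^*$ operator topology is a right inverse of the restriction map $L^\infty(G)\to I^*$. The kernel of that map is $I^\perp$.

(iv) $\Rightarrow$ (iii). The space $I^*=L^\infty(G)/I^\perp$ is isomorphic to a complemented subspace of $L^\infty(G)$, so it is injective. A Banach space with injective dual is an ${\cal L}_1$-space \cite{LR}.

(iii) $\Rightarrow$ (ii) is Grothendieck's theorem, and (ii) $\Rightarrow$ (i) is clear. \eproof

\section{An application to compact abelian groups}

Now let $G$ be compact and abelian. The space $L^1_\Lambda(G)$ is the closed ideal with hull $\Gamma\setminus\Lambda$.

\begin{corollary}\label{cor-4.1}
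For $\Lambda\subset\Gamma$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] every bounded operator from $L^1_\Lambda(G)$ into $\ell^2$ is 2-summing;
\item[(ii)] $L^1_\Lambda(G)$ is an ${\cal L}_1$-space;
\item[(iii)] $L^1_\Lambda(G)$ is complemented in $L^1(G)$;
\item[(iv)] $\Lambda$ belongs to the coset ring.
\end{itemize}
If $\gt(L^1_\Lambda(G))\le K$, the translation invariant projection onto $L^1_\Lambda(G)$ has norm at most $L(K)$. In particular, every translation invariant subspace of $L^1(G)$ isomorphic to $L^1$ is complemented.
\end{corollary}

\bproof The indicator of a coset is the Fourier transform of a measure of norm one. So Theorem \ref{thm-3.1} gives (i) $\Rightarrow$ (iv) $\Rightarrow$ (iii) and the norm estimate. It also gives (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i), because a complemented subspace has a complemented annihilator. \eproof

\bremark For finite abelian $G$ it follows that the norm of the invariant projection onto $L^1_\Lambda(G)$ is bounded by a function of the Banach--Mazur distance from $L^1_\Lambda(G)$ to $\ell^1_{|\Lambda|}$ alone. For arbitrary subspaces of $L^1$, Bourgain's example \cite{B} shows that projection constants admit no such bound.

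\medskip
For quasi-Cohen sets we can say more.

\begin{theorem}\label{thm-4.1}
Let $\Lambda$ be a quasi-Cohen set which is not in the coset ring. Then $L^1(G)/L^1_\Lambda(G)$ contains $c_0$. Consequently:
\begin{itemize}
\item[(i)] $L^1_\Lambda(G)$ is uncomplemented in its second dual;
\item[(ii)] $L^1_\Lambda(G)$ fails Gordon--Lewis local unconditional structure, and so is not isomorphic to a complemented subspace of a Banach lattice.
\end{itemize}
\end{theorem}

\bproof Let $\hat\nu$ vanish off $\Lambda$ and have modulus at least 1 on $\Lambda$. Then (\ref{eq-2.1}) holds with $b=|\hat\nu|^2$. By Lemma \ref{lem-1.3}, no infinite sequence is isolated in $\Lambda$. By Theorem \ref{thm-2.1}, some infinite sequence is therefore isolated in $\Gamma\setminus\Lambda$. Apply Lemma \ref{lem-1.4}, and then (KP) and (J). \eproof

\bremark The quasi-Cohen hypothesis cannot be omitted here, since $L^1_\Lambda(G)$ is isomorphic to a Hilbert space when $\Lambda$ is a Sidon set.

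\section{An uncomplemented invariant copy of $L^1$ on a non-abelian group}

\begin{theorem}\label{thm-5.1}
There is a compact metrizable solvable group $G$ such that $L^1(G)$ has an uncomplemented closed left invariant subspace isomorphic to $L^1[0,1]$.
\end{theorem}

We shall construct an equivariant operator which is bounded below in the $L^1$-norm but not in the $L^\infty$-norm. As in \cite{B}, it has two parts, one of which detects functions with high peaks.

Let $J$ be a countable set, and equip $D=\Z_3^J$ and $\Sigma=\{-1,1\}^J\subset D$ with their uniform product probabilities. For $j\in J$ put $\xi_j(x)=\exp(2\pi ix_j/3)$, and let $R$ be the closed span of the functions $\xi_j^{\pm1}$ in $L^1(D)$. By Khinchin's inequality, the $L^1$- and $L^2$-norms are equivalent on $R$. For a character $w$ of $D$, let $|w|$ be the number of coordinates on which it depends. We use the following case of the general hypercontractivity theorem \cite[Chapter 10]{O} (with $q=5/2$ and $\lambda=1/3$).

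\fact{H}{For real $f\in L^2(D)$ one has $\sum_w2^{-|w|}|\hat f(w)|^2\le\|f\|_{5/3}^2$.}

Define $V:L^1(D)\to L^1(D\times\Sigma)$ by
\[
Vf(a,s)=f(a-s)+f(a)+f(a+s).
\]
Then $V$ vanishes on $R$. Nasseri \cite{N} has constructed an operator on $L^1$ with closed range whose kernel is the span of the Rademacher functions. We need the following analogue of his result for the particular operator $V$.

\begin{lemma}\label{lem-5.1}
There is a constant $C$ such that $\dist_{L^1}(f,R)\le C\|Vf\|_1$ for all $f\in L^1(D)$.
\end{lemma}

\bproof Any two of the points $a-s$, $a$, $a+s$ have the joint distribution of $(a,a+s)$, and $\E_s w(s)=(-1/2)^{|w|}$. Hence for $f\in L^2(D)$
\begin{equation}\label{eq-5.1}
\|Vf\|_2^2=\sum_w\bigl(3+6(-\tfrac12)^{|w|}\bigr)|\hat f(w)|^2\ge\dist_{L^2}(f,R)^2 .
\end{equation}
In the same way, (H) gives for measurable $U\subset D$
\begin{equation}\label{eq-5.2}
\Pr(a\in U,\ a+s\in U)\le\Pr(a\in U)^{6/5}.
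\end{equation}

Let $\|f\|_1=1$ and $\delta=\|Vf\|_1$. Put $F(t)=\Pr(|f|>t)$ and $\tau(\lambda)=\int_\lambda^\infty F(t)\,dt$, so that $F(t)\le1/t$ and $\tau\le1$. If $|f(a)|>t$, then one of $|Vf(a,s)|$, $|f(a+s)|$, $|f(a-s)|$ exceeds $t/3$. By (\ref{eq-5.2}),
\[
F(t)\le\Pr(|Vf|>t/3)+2F(t/3)^{6/5}.
\]
Integrating over $t>3\lambda$, we get $\tau(3\lambda)\le3\delta+6\lambda^{-1/5}\tau(\lambda)$. Put $\lambda_0=54^5$. By induction on $r\ge0$,
\[
\tau(3^r\lambda_0)\le4\delta+9^{-r}.
\]
Let $\lambda=3^r\lambda_0$, and let $f_\lambda=f\min(1,\lambda/|f|)$. Then $\|f-f_\lambda\|_1=\tau(\lambda)$, and
\[
\|Vf_\lambda\|_2^2\le3\lambda\|Vf_\lambda\|_1\le3\lambda\bigl(\delta+3\tau(\lambda)\bigr)
\le3\lambda_0\bigl(13\cdot3^r\delta+3^{1-r}\bigr).
\]
By (\ref{eq-5.1}), $\dist_{L^1}(f,R)\le\tau(\lambda)+\|Vf_\lambda\|_2$. Choosing first $r$ large and then $\delta_0>0$ small, we conclude that
\[
\|f\|_1=1,\quad\|Vf\|_1\le\delta_0\quad\Longrightarrow\quad\dist_{L^1}(f,R)\le\tfrac14 .
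\]
Any $f\notin R$ can be changed by an element of $R$, and then normalized, so that $\|f\|_1=1$ and $\dist_{L^1}(f,R)\ge1/2$. The lemma follows with $C=1/\delta_0$. \eproof

We now describe the group. Let $Q_m=\Z_2^m$, with the Hamming distance $d$. Let $Q=\prod_{m\ge1}Q_m$, and take for $J$ the disjoint union of the sets $Q_m$. The group $Q$ acts on $J$ by $pj=p_m+j$ for $j\in Q_m$, and on $D$ by $(px)_j=x_{pj}$. Put $\Omega=D\times Q$. Let $G$ be the group of all transformations
\[
(x,q)\mapsto(a+s\cdot px,\ p+q),\qquad(a,s,p)\in D\times\Sigma\times Q,
\]
of $\Omega$, where $s\cdot px$ is the coordinatewise product. Thus $G=S_3^J\rtimes Q$ is compact, metrizable and solvable. Its Haar measure is the product measure on $D\times\Sigma\times Q$.

For $k\in\Z_3$, the element $(a,s,p)$ sends the point $((k,k,\dots),0)$ to $(a+ks,p)$. Hence each of the three maps taking $f$ to the function $f(a+ks,p)$ is an isometry of $L^1(\Omega)$ into $L^1(G)$ which intertwines the action on $\Omega$ with left translation. Letting $V$ act in the first variable, we regard it as an equivariant operator from $L^1(\Omega)$ into $L^1(G)$. Put
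\[
Y=\{f\in L^1(\Omega):\ f(\cdot,p)\in R\mbox{ for almost all }p\}.
\]
Then $V$ vanishes on $Y$. Lemma \ref{lem-5.1}, applied to the values of simple functions $Q\to L^1(D)$, gives by density
\begin{equation}\label{eq-5.3}
\dist(f,Y)\le C\|Vf\|_1\qquad(f\in L^1(\Omega)).
\end{equation}

Let $t=(t_m)$ be a random element of $Q$ whose components are independent, $t_m$ being uniformly distributed over the $m$ unit vectors of $Q_m$. For $p\in Q$ put
\[
A(p,t)=\bigcup_{m\ge1}\{j\in Q_m:\ d(p_m+t_m,j)=d(p_m,j)+1\le m/4\}.
\]
For $A\subset J$, let $E_A$ be the conditional expectation on $L^1(D)$ with respect to the coordinates in $A$. Define
\[
Wf(\cdot,p)=\E_t\,E_{A(p,t)}f(\cdot,p+t).
\]
This is a contraction on $L^1(\Omega)$. It commutes with the action of $G$, because $E_A$ commutes with the maps $x\mapsto a+s\cdot x$ and because $A(p'+p,t)=p'A(p,t)$. Since $E_A\xi_j^{\pm1}=1_A(j)\xi_j^{\pm1}$, it maps $Y$ into $Y$.

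\begin{lemma}\label{lem-5.2}
(a) There is $c>0$ such that $\|f-Wf\|_1\ge c\|f\|_1$ for all $f\in Y$.

(b) For each $m\ge25$ there is $f_m\in Y$ with $\|f_m\|_\infty=1$ and $\|f_m-Wf_m\|_\infty\le2/\sqrt m$.
\end{lemma}

\bproof (a) Fix $q\in Q$ and $j\in Q_m$. The event $j\in A(q+t,t)$ requires that $q_m$ and $j$ differ in at most $m/4$ places, and that $t_m$ correspond to one of these places. Its probability is therefore at most $1/4$. By orthogonality,
\[
\E_t\|E_{A(q+t,t)}g\|_2^2\le\tfrac14\|g\|_2^2\qquad(g\in R).
\]
For $f\in Y$, the substitution $q=p+t$ now gives
\[
\int_Q\|Wf(\cdot,p)\|_2\,dp\le\int_Q\E_t\|E_{A(q+t,t)}f(\cdot,q)\|_2\,dq
\le\frac12\int_Q\|f(\cdot,q)\|_2\,dq .
\]
The last integral is an equivalent norm on $Y$, and (a) follows.

(b) Fix $j\in Q_m$, write $l=d(p_m,j)$, and put $f_m(x,p)=\xi_j(x)(1-l/\sqrt m)_+$. Then
\[
Wf_m(x,p)=\xi_j(x)\,\Pr\bigl(j\in A(p,t)\bigr)\Bigl(1-\frac{l+1}{\sqrt m}\Bigr)_+ .
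\]
If $l\ge\sqrt m$, both $f_m$ and $Wf_m$ vanish at $(x,p)$. If $l<\sqrt m$, then $l+1\le m/4$, so the probability equals $1-l/m\ge1-1/\sqrt m$. In both cases $|f_m-Wf_m|\le2/\sqrt m$. \eproof

\noindent{\bf Proof of Theorem \ref{thm-5.1}.} Define a bounded equivariant operator $N:L^1(\Omega)\to L^1(G)$ by
\[
Nf(a,s,p)=Vf(a,s,p)+u(a+s,p)-u(a-s,p),\qquad u=f-Wf .
\]
We first show that $N$ is bounded below. The function $Vf$ is the even part of $Nf$ under $s\mapsto-s$, so $\|Vf\|_1\le\|Nf\|_1$.

Suppose that $f\in Y$. Then $Vf=0$ and $u\in Y$. Put $x=a+s$. Then $x$, $s$ and $p$ are independent, and $a-s=x+s$ in $D$. Also $\E_su(x+s,p)=-\frac12u(x,p)$. So the conditional expectation of $Nf$ given $(x,p)$ is $\frac32u(x,p)$. By Lemma \ref{lem-5.2}(a), $\|Nf\|_1\ge c\|f\|_1$.

For general $f$, (\ref{eq-5.3}) gives $y\in Y$ with $\|f-y\|_1\le2C\|Nf\|_1$. Then
\[
c\|y\|_1\le\|Ny\|_1\le(1+2C\|N\|)\|Nf\|_1 .
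\]
Thus $N$ is bounded below. Its range $X$ is a closed left invariant subspace of $L^1(G)$ isomorphic to $L^1(\Omega)$, and hence to $L^1[0,1]$.

Suppose that $X$ is complemented. Averaging over $G$ \cite{R2}, we obtain a projection onto $X$ which commutes with left translations. This yields an equivariant operator $M:L^1(G)\to L^1(\Omega)$ with $MN=\mathrm{id}$. Identify $L^1(\Omega)$ with the space of functions in $L^1(G)$ which do not depend on $s$. An operator on $L^1(G)$ commuting with left translations is right convolution with a measure of the same norm \cite{W}. Hence $\|Mg\|_\infty\le\|M\|\,\|g\|_\infty$ for $g\in L^\infty(G)$. For the functions of Lemma \ref{lem-5.2}(b) we have $Vf_m=0$, and so
\[
1=\|f_m\|_\infty\le\|M\|\,\|Nf_m\|_\infty\le4\|M\|/\sqrt m .
\]
This is impossible for large $m$. \eproof

\end{document}
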